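# The crepant resolution conjecture for all partial resolutions of Kleinian singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the equivariant Gromov–Witten classes of every crepant partial resolution of a Kleinian singularity, in every genus and on every twisted sector. They are obtained from those of the minimal resolution by an explicit affine change of variables. For foldings of ADE resolutions, this extends Ma's formula from the untwisted sector to the whole theory and proves Ma's conjecture. For $[\mathbb C^2/G]$ it proves the Bryan–Gholampour conjecture, including types $E_6,E_7,E_8$.

## 1. Introduction

Let $G\subset SL_2(\mathbb C)$ be a nontrivial finite group. Let $Y$ be the minimal resolution of $\mathbb C^2/G$, with exceptional curves $C_j$, $j\in I$. For $J\subset I$, contracting the curves indexed by $J$ gives a surface $X$. Let $\mathcal X$ be the orbifold with coarse space $X$ and stabilisers only at the singular points.

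For $J=I$ we get $[\mathbb C^2/G]$. If $G'\triangleleft G$ and $Z$ is the minimal resolution of $\mathbb C^2/G'$, then $[Z/(G/G')]$ is also of this form. The four families of *foldings* in [Ma] are of this kind, with $G/G'=\mathbb Z_2$ or $\mathbb Z_3$.

### Previous results

The crepant resolution conjecture of Ruan and Bryan–Graber [BGr] predicts that $\mathcal X$ and $Y$ have the same Gromov–Witten theory after analytic continuation. Bryan and Gholampour computed the quantum cohomology of $Y$ and made the prediction explicit for $[\mathbb C^2/G]$ [BG, Conjecture 11].

* **Type A** is known in genus zero [CCIT], for toric partial resolutions [CIJ], and in higher genus [Zh, BCR, H2].
* **Type D** is known for $J=I$. Hu proved genus zero [H1]. Brini and Ma proved the all-genus descendant and integral versions [BM].
* **Type E** has, to my knowledge, remained open. Li and Perroni proved the three-point statement for $J=I$ by exact matrix computations [LP]. Hu reduced the all-genus ancestor statement to genus zero and a vanishing conjecture [H2].
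* **For foldings**, Ma computed the genus-zero product on the untwisted sector [Ma, Theorem 1.1] and conjectured the full product [Ma, Conjecture 1.2].

### The theorem

We work equivariantly for the scaling action of $T=\mathbb C^*$. All classes are homogeneous, so we set the equivariant parameter $\nu$ to $1$.

Let $\Delta\subset\mathfrak h$ be the root system of $G$, with Weyl group $W$ and simple roots $\alpha_j$ of square $2$. Identify $H=H_T^*(Y)$ with $\mathbb C1\oplus\mathfrak h$ by $\alpha_j\leftrightarrow-\mathrm i[C_j]$. The Poincaré pairing is then the given form on $\mathfrak h$, together with $(1,1)=1/|G|$ and $(1,\mathfrak h)=0$. Curve classes form the root lattice, and $\int_\beta t=\mathrm i(\beta,t)$. Put $q^\beta=e^{\mathrm i(\beta,t)}$. By [BG], the quantum product of $a,b\in\mathfrak h$ at $t\in\mathfrak h$ is

$$a\star b=|G|(a,b)\,1+\sum_{\alpha\in\Delta^+}\cot\frac{(\alpha,t)}2\,(\alpha,a)(\alpha,b)\,\alpha. \tag{1}$$

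A singular point $p\in X$ has a local group $\Gamma_p$ and a root system $\Delta_p\subset\mathfrak h_p$. Put $\Delta_J=\bigcup\Delta_p$ and $\mathfrak h_J=\bigoplus\mathfrak h_p$. Label the curves over $p$ by the nontrivial irreducible representations $\rho$ of $\Gamma_p$, so that the tautological bundle of $\mathrm{Hom}_{\Gamma_p}(\rho,\mathbb C[z_1,z_2])$ has degree $\delta_{\rho\rho'}$ on $C_{\rho'}$ [GV].

Write $d_\rho=\dim\rho$. Write the eigenvalues of $\gamma\in\Gamma_p$ as $e^{\pm2\pi\mathrm i\theta_\gamma}$ with $0\le\theta_\gamma\le\frac12$, and let $Z(\gamma)$ be its centraliser. Define $t_p\in\mathfrak h_p$, and $e_\gamma\in\mathfrak h_p$ for $\gamma\neq1$, by

$$(\alpha_\rho,t_p)=\frac{2\pi d_\rho}{|\Gamma_p|},\qquad(\alpha_\rho,e_\gamma)=\frac{2\sin(\pi\theta_\gamma)\,\overline{\chi_\rho(\gamma)}}{|Z(\gamma)|}. \tag{2}$$

Identify the Chen–Ruan cohomology of $\mathcal X$ with $H$ as follows. The untwisted sector is $\mathbb C1\oplus\mathfrak h_J^\perp$, by pullback. The fundamental class of the sector $\gamma$ is $e_\gamma$. A marking lies in this sector when one anticlockwise turn around it changes a local lift to $\mathbb C^2$ by $\gamma$.

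Take $D\in\mathfrak h_J^\perp$ and $x=\sum x_\gamma e_\gamma\in\mathfrak h_J$. For a curve class $\beta=\sum_{j\notin J}n_j\alpha_j$ of $X$, put $Q^\beta=\prod Q_j^{n_j}=e^{\mathrm i(\beta,D)}$. The Gromov–Witten classes [AGV] are

$$\Omega^{\mathcal X}_{g,n}(a_1,\dots,a_n)=\sum_{\beta,m}\frac{Q^\beta}{m!}\,\mathrm{st}_*\Big(\prod_{k\le n}\mathrm{ev}_k^*a_k\prod_{k>n}\mathrm{ev}_k^*x\cap[\overline{\mathcal M}_{g,n+m}(\mathcal X,\beta)]^{\rm vir}\Big).$$

They lie in $H^*(\overline{\mathcal M}_{g,n})[[Q,x]]$ and form a cohomological field theory (CohFT). The case $J=\emptyset$ is $\Omega^Y$.

**Theorem.** *For every $G$ and all $g,n$ with $2g-2+n>0$, the class $\Omega^Y_{g,n}$ is a rational function of the $q^{\alpha_j}$. For every $J$, after the substitution*
$$t=D+\sum_pt_p+x,$$
*it is regular at $Q=x=0$, and its Taylor series is $\Omega^{\mathcal X}_{g,n}$.*

**Corollary.**

1. *The big quantum product of $\mathcal X$, on all sectors, is (1) at $t=D+\sum t_p+x$.*
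2. *Ma's conjecture holds for all four families of foldings.*
3. *The Bryan–Gholampour conjecture and its all-genus ancestor version hold for every $G$.*

For part 2, equation (2) with $\Gamma_p=\mathbb Z_3$ gives
$$\int_{C_j}t=\frac{2\pi\mathrm i}3+\frac{2\mathrm i}3\sum_k\sin\frac{k\pi}3\,e^{-2\pi\mathrm ijk/3}x_k,$$
which is Ma's substitution. For $\mathbb Z_2$ it gives $\pi\mathrm i-\mathrm ix$. This differs from Ma's by the reflection in the contracted root, which is a symmetry of (1).

We do not address the integral ($K$-theoretic) refinement proved in type D in [BM].

### Method

As proposed in [H2], and carried out for types A and D in [BCR, BM], we compare Givental $R$-matrices. There are two new ingredients.

First, the orbifold point lies on the axis of a bipartite affine Coxeter element (for such elements in the McKay correspondence, see [St]). On this axis the quantum differential equation becomes Gauss's hypergeometric equation, uniformly in $G$. This settles $J=I$ (§§3–4).

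Second, for general $J$, the WDVV equations and Getzler's relation reduce all positive degrees to one number for each uncontracted curve (§§5–7).

## 2. Reconstruction from genus zero

We use the Givental–Teleman theorem [Gi, Te], with the conventions of [PPZ]. Let $\Omega$ be a CohFT with unit on $H$, over an algebraically closed field $\mathbb F\supset\mathbb C$, whose degree-zero part $\Omega^{\rm top}$ is semisimple. Then $\Omega=R.\Omega^{\rm top}$ for a unique $R=1+R_1z+\cdots$ that is *symplectic*, meaning $R(z)R^*(-z)=1$.

Suppose also that $\mathbb F$ has commuting derivations $\partial_a$, linear in $a\in H$, with

$$\partial_a\Omega_{g,n}(\cdots)=\pi_*\Omega_{g,n+1}(\cdots,a). \tag{3}$$

This says that the Taylor series of $\Omega$ is its formal shift. Let $f$ be a *normalised idempotent*, that is, a vector with $(f,f)=1$ and $a\star f=u(a)f$ for all $a$. Then

$$z\,\partial_a(Rf)=\big(a\star-u(a)\big)Rf. \tag{4}$$

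Every $\Omega^{\mathcal X}$ satisfies (3), by its definition and the divisor equation. Cohomological degrees below are complex degrees.

**Lemma 1.** *Let $R,R'$ be symplectic, with $R'-R=Sz^k+O(z^{k+1})$ and $S\ne0$ diagonal in the idempotent basis. Then $k=2g-1$ for some $g\ge1$. The degree $2g-1$ part of $(R'.\Omega^{\rm top}-R.\Omega^{\rm top})_{g,1}(a)$ is $\Omega^{\rm top}_{g,1}(Sa)$ times a fixed nonzero class.*

*Proof.* The symplectic condition gives $S+(-1)^kS^*=0$. Since $S^*=S$, the integer $k$ is odd. In the graph sum, each $R_l$ carries degree $l$, so the difference in degree $k$ is linear in $S$. The vertex, leg and edge terms give $\Omega^{\rm top}_{g,1}(Sa)$ times
$$\kappa_k-\psi^k+\tfrac12\sum\iota_*\frac{\psi'^k+\psi''^k}{\psi'+\psi''},$$
where $\iota$ runs over the boundary gluing maps. By Mumford's formula this is a nonzero multiple of $\mathrm{ch}_{2g-1}(\mathbb E)$, hence of $\lambda_g\lambda_{g-1}\neq0$ (see [FP]). ∎

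Consider the following condition, for all $g\ge1$:

$$\text{the degree }2g-1\text{ part of }\Omega_{g,1}(a)\text{ is }-2(a,1)\,\lambda_g\lambda_{g-1}. \tag{$*$}$$

**Lemma 2.** *$\Omega^{\mathcal X}$ satisfies $(*)$ for untwisted $a$. It satisfies $(*)$ for $a\in\mathfrak h_p$ if $\Gamma_p$ is cyclic, or if $[\mathbb C^2/\Gamma_p]$ satisfies $(*)$.*

*Proof.* With $\nu$ restored, $\Omega_{g,1}(a)$ is homogeneous of degree $2g-2$ for $a=1$, and of degree $2g-1$ for $a\in\mathfrak h$. Proper components of the moduli spaces contribute polynomials in $\nu$. They therefore affect $(*)$ only for $a\in\mathfrak h$, and only through the non-equivariant limit. There are three kinds of components.

*Positive degree.* These are proper, and we use the deformation argument of [BG, Ma]. Restrict the simultaneous resolution [Sl] to a general line in $\mathfrak h_J^\perp$, and contract the curves indexed by $J$ in every fibre. The singularity types are constant, so the family is locally trivial near the singular points. It gives a smooth family of orbifolds with central fibre $\mathcal X$, whose other fibres have affine coarse spaces. By deformation invariance, the non-equivariant contribution is zero.

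*Constant maps with trivial monodromy.* These contribute $\int_{\mathcal X}a\,e_T(\mathbb E^\vee\boxtimes T\mathcal X)$. Since $c_1^T(T\mathcal X)=2$, the degree $2g-1$ part is the right side of $(*)$.

*Maps to $B\Gamma_p$ with nontrivial monodromy.* These are proper. An untwisted divisor restricts to zero non-equivariantly. For $a\in\mathfrak h_p$, the contribution comes from the top Chern class of the obstruction bundle, so it is the same as for $[\mathbb C^2/\Gamma_p]$. If $\Gamma_p$ is cyclic, that bundle has positive rank and splits as $E_1\oplus E_2$ with

$$c(E_1)\,c(E_2^\vee)=1 \tag{5}$$

by [BGP, Proposition 3.2]. Its top Chern class therefore vanishes. ∎

The *walls* are the hyperplanes $(\alpha,t)\in2\pi\mathbb Z$. At a real point off the walls, the operators $a\star$ for real $a$ are commuting symmetric operators on a Euclidean space. So (1) is semisimple there, and hence generically.

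Let $\mathbb F$ be an algebraically closed differential extension of $\mathbb C(q)$, and let $\Omega^{\rm top}$ be defined by (1). Call a symplectic $R$ over $\mathbb F$ *admissible* if it satisfies (4) and $R.\Omega^{\rm top}$ satisfies $(*)$.

**Proposition 3.** *There is exactly one admissible $R$ over $\mathbb F$. It has entries in $\mathbb C(q)$, it is the $R$-matrix of $\Omega^Y$, and $R(wt)=wR(t)w^{-1}$ for $w\in W$.*

*Proof.* By (4), the first nonzero coefficient of the difference of two admissible matrices is diagonal. Lemma 1 then contradicts $(*)$. This proves uniqueness.

Let $R$ be the $R$-matrix of $\Omega^Y$, over the algebraic closure of the fraction field of $\mathbb C[[q]]$. It is admissible by Lemma 2. We show by induction that $R_k$ is algebraic over $\mathbb C(q)$.

Equation (4) expresses the off-diagonal part of $R_k$ through $R_{k-1}$. For even $k$, the symplectic condition expresses the diagonal part $S$ through lower coefficients. For odd $k$, apply Lemma 1 to $R\exp(-Sz^k)$ and $R$. Then $(*)$ becomes a linear system over $\overline{\mathbb C(q)}$ that determines $S$.

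Both $\mathrm{Gal}(\overline{\mathbb C(q)}/\mathbb C(q))$ and $W$ preserve admissibility. Uniqueness now gives rationality and equivariance. ∎

In particular $\Omega^Y$ is rational. From now on $R$ denotes this matrix.

## 3. The $R$-matrix on a wall

**Lemma 4.** *Let $\xi$ be a holomorphic vector field near $t_1\in\mathfrak h$. Suppose that $\xi\star$ extends holomorphically to $t_1$ and has a simple eigenvalue there. Let $f$ be the corresponding holomorphic unit eigenvector. Then $f$ is a normalised idempotent, and all coefficients of $Rf$ are holomorphic near $t_1$.*

*Proof.* All multiplication operators commute with $\xi\star$, so $f$ is a common eigenvector. Write $Rf=\sum r_kz^k$, and let $r_k^\perp$ be the component of $r_k$ orthogonal to $f$. Equation (4) gives $(dr_k,f)=0$, and hence

$$\big(\xi\star-u(\xi)\big)r_k^\perp=\partial_\xi r_{k-1},\qquad d(r_k,f)=(r_k^\perp,df). \tag{6}$$

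If $r_{k-1}$ is holomorphic, the first equation shows that $r_k^\perp$ is holomorphic. The second then shows that $(r_k,f)$ is holomorphic. ∎

Taking $\xi$ constant and general, we see that $R$ is regular at every semisimple point.

**Lemma 5.** *There is a scalar series $c(z)=1+O(z)$ with the following property. Suppose $t_1$ lies on a wall with root $\alpha$, and all other walls through $t_1$ are orthogonal to it. Then there is a normalised idempotent $f$ such that $Rf$ is holomorphic near $t_1$ and $(Rf)(t_1)=c(z)\,\alpha/\sqrt2$.*

*Proof.* Let $\ell=(\alpha,t)-2\pi k$ define the wall, and put $\xi=\ell\alpha$. Write $\alpha\otimes\alpha$ for the operator $b\mapsto(\alpha,b)\alpha$. By (1) and orthogonality,
$$\xi\star=4\,\alpha\otimes\alpha+\ell\cdot(\text{holomorphic}).$$
So Lemma 4 applies, with $f=\alpha/\sqrt2$ on the wall. There $\xi=0$, so (6) shows that $r_k^\perp=0$ and that $(r_k,f)$ is locally constant along the wall.

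The allowed points form a connected subset of the complex wall, so each wall has a single series $c(z)$. The matrix $R$ is $W$-equivariant and invariant under translation by $2\pi$ times the weight lattice. These symmetries act transitively on the walls. ∎

## 4. The orbifold $[\mathbb C^2/G]$

In this section $J=I$, and $p$ is the only singular point.

### 4.1. Class functions

Give the class functions on $G$ the pairing $|G|^{-1}\sum\phi(\gamma)\phi'(\gamma^{-1})$. Let $\Theta$ be multiplication by $\theta_\gamma$, and put $B=2\sin\pi\Theta$. Then $B^2$ is multiplication by $2-\chi_{\mathbb C^2}$. By the McKay correspondence, the Gram matrix of the $B\chi_\rho$ is the affine Cartan matrix.

We may therefore identify $H$ isometrically with the class functions, so that $\alpha_\rho=B\chi_\rho$ and the unit is the indicator of the identity. By (2), $e_\gamma$ is the indicator of the conjugacy class of $\gamma$. The trivial representation gives

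$$\alpha_0=\sum_{(\gamma)}2\sin(\pi\theta_\gamma)\,e_\gamma, \tag{7}$$

which is minus the highest root. The fundamental alcove is the real region where all the functions
$$\ell_\rho(t_p+x)=2\pi d_\rho/|G|+(\alpha_\rho,x)$$
are positive, the trivial $\rho$ included.

At $x=0$, the algebra of $[\mathbb C^2/G]$ is the convolution algebra of class functions [JK]. Its normalised idempotents are the $\chi_\rho$. By Tseng's Grothendieck–Riemann–Roch calculation [Ts], its $R$-matrix is $E(\Theta,z)$, where
$$E(\theta,z)=\exp\Big(-\sum_{k\ge1}\frac{B_{2k}(\theta)}{k(2k-1)}z^{2k-1}\Big)$$
and the $B_{2k}$ are Bernoulli polynomials.

### 4.2. The Coxeter axis

Assume $-1\in G$. This excludes only the cyclic groups of odd order. Put
$$(\epsilon\phi)(\gamma)=\phi(-\gamma),\qquad N=\tfrac14-\Theta,\qquad L=N\epsilon.$$
Since $\theta_{-\gamma}=\frac12-\theta_\gamma$, the involution $\epsilon$ anticommutes with $N$ and $L$. Hence
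$$e^{sL}=\cos(sN)+\sin(sN)\,\epsilon.$$
Call $\rho$ *even* or *odd* according to the sign in $\epsilon\chi_\rho=\pm\chi_\rho$. Distinct roots $\alpha_\rho$ of the same parity are orthogonal.

Put $v=e_{-1}$ and $t(s)=t_p+sv$. Then $\ell_\rho(t(s))=2d_\rho(\pi\pm s)/|G|$, with the plus sign for even $\rho$. So the line crosses the alcove for $-\pi<s<\pi$. The walls through $t(-\pi)$ are exactly the even walls of the alcove, and those through $t(\pi)$ are exactly the odd ones.

**Lemma 6.** *At $t(s)$,*
$$v\star=\frac{e^{2sL}\epsilon-\sin(s/2)}{\cos(s/2)}=e^{sL}\,\frac{\epsilon-\sin(s/2)}{\cos(s/2)}\,e^{-sL}.$$

*Proof.* The product of the reflections in the even roots (upper sign), or in the odd roots (lower sign), is
$$1-B\,\frac{1\pm\epsilon}2\,B=\sin(2\pi N)\mp\cos(2\pi N)\,\epsilon=\mp e^{\mp2\pi L}\epsilon.$$
Here we used $\epsilon B\epsilon=2\cos\pi\Theta$. Both products send $v$ to $-v$. The corresponding products of affine reflections thus preserve the line and act on it as the reflections at $s=\mp\pi$.

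It follows that the line meets walls exactly at the points $s_n=(2n+1)\pi$, and that the walls at each such point are mutually orthogonal. Let $w_n$ be the product of their linear reflections. We have just computed $w_{-1}$ and $w_0$. The relation $w_{n+1}=w_nw_{n-1}w_n$ gives
$$w_n=(-1)^ne^{2s_nL}\epsilon.$$

By (1), $v\star$ has a simple pole at $s_n$ with residue $2\sum\alpha\otimes\alpha=2(1-w_n)$, the sum being over these walls. The claimed expression has the same poles and residues.

Both sides have a common real period and finite limits as $\operatorname{Im}s\to\pm\infty$. For $v\star$, the two limits of each contributing cotangent are opposite. So the average of the two limits of $v\star$ exchanges $1$ and $v$ and kills $\{1,v\}^\perp$.

The claimed expression has the same average. Indeed, on $\{1,v\}^\perp$ the eigenvalues of $N$ lie in $(-\frac14,\frac14)$, so the limits are $\mp\mathrm i$. On the span of $1$ and $v$, the expression equals $\epsilon+(4N-1)\tan(s/2)$. Liouville's theorem finishes the proof. ∎

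**Proposition 7.** *At $t_p$, the normalised idempotents of (1) are the $\chi_\rho$, and*
$$R(t_p)=c(z)\,E(\Theta,z)/E(\tfrac14,z).$$

*Proof.* Let $\rho$ be even. Apply Lemma 5 to $\alpha_\rho$ at $t(-\pi)$, and continue $f$ along $-\pi<s<\pi$, where the product is semisimple. Write $Rf=c(z)e^{sL}y(s)$.

Since $B=\sqrt2(\cos\pi N-\sin\pi N)$, we have $\alpha_\rho/\sqrt2=e^{-\pi L}\chi_\rho$. So $y(-\pi)=\chi_\rho$. By Lemma 6, $e^{-sL}f$ is an eigenvector of $\epsilon$, and by continuity it is even. Equation (4) in the direction $v$ therefore reads
$$z(y'+Ly)=\frac{\epsilon-1}{\cos(s/2)}\,y.$$
In terms of the even and odd parts of $y$, this is

$$y_+'=Ny_-,\qquad y_-=-\tfrac z2\cos(s/2)\,(y_-'+Ny_+). \tag{8}$$

These equations and $y_+(-\pi)$ determine $y$, order by order in $z$.

Put $b=2/z+\frac12$ and
$$\Phi(s)={}_2F_1\Big(2N,-2N;b;\frac{1+\sin(s/2)}2\Big).$$
This is a power series in $z$ with constant term $1$. Its other coefficients are even polynomials in $N$ divisible by $N^2$. We have $\Phi(-\pi)=1$, and the hypergeometric equation says
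$$\Phi''+\frac{2}{z\cos(s/2)}\Phi'+N^2\Phi=0.$$
So the solution of (8) is $y_+=\Phi\chi_\rho$, $y_-=N^{-1}\Phi'\chi_\rho$. At $s=0$ we get $f=\chi_\rho$ and
$$y(0)=\sum_{k\ge0}\frac{(2N)_k(-2N)_k}{k!\,(b)_k\,2^k}\Big(1+\frac k{2N}\Big)\chi_\rho={}_2F_1\big(1+2N,-2N;b;\tfrac12\big)\chi_\rho.$$

Bailey's classical summation formula is
$${}_2F_1(a,1-a;b;\tfrac12)=\frac{\Gamma(\frac b2)\Gamma(\frac{b+1}2)}{\Gamma(\frac{b+a}2)\Gamma(\frac{b+1-a}2)}.$$
It turns our series into
$$\frac{\Gamma(z^{-1}+\frac14)\,\Gamma(z^{-1}+\frac34)}{\Gamma(z^{-1}+\Theta)\,\Gamma(z^{-1}+1-\Theta)},$$
whose Stirling expansion is $E(\Theta,z)/E(\frac14,z)$. To see that this is an identity of formal series, treat $N$ as a scalar. When $2N$ is an integer, the sum terminates and the identity holds. Each coefficient of $z$ is polynomial in $N$, so it holds for all $N$.

For odd $\rho$, replace $(s,\epsilon)$ by $(-s,-\epsilon)$. This gives the same value at $s=0$. ∎

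**Proposition 8.** *The Theorem holds for $J=I$ if $-1\in G$.*

*Proof.* The pairing, the unit and the normalised idempotents determine a semisimple Frobenius algebra. So $\Omega^Y$ at $t_p$ and $\Omega^{\mathcal X}$ at $x=0$ have the same degree-zero part. By Proposition 7, their $R$-matrices differ by a scalar series.

Both theories satisfy $(*)$ for $a=1$, by Lemma 2. Also $\Omega^{\rm top}_{g,1}(1)=\sum_\rho(|G|/d_\rho)^{2g-2}\ne0$. Lemma 1 forces the scalar series to be $1$. Thus the two CohFTs agree at this point, and by (3) so do all their derivatives. ∎

### 4.3. Cyclic groups

For the cyclic group of order $n$, put $\zeta=e^{2\pi\mathrm i/n}$, $\gamma_k=\mathrm{diag}(\zeta^k,\zeta^{-k})$ and $\chi_j(\gamma_k)=\zeta^{jk}$. Write $\alpha_j=\varepsilon_{j-1}-\varepsilon_j$ and $\eta_m=e^{(2m+1)\pi\mathrm i/n}$. By (2), the coordinates of $t=t_p+x$ are

$$t_m=\pi-\frac{(2m+1)\pi}n-\frac{\mathrm i}n\sum_{k=1}^{n-1}\eta_m^{-k}x_k,\qquad0\le m<n. \tag{9}$$

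For odd $n$ we need the genus-zero statement, which is due to [CCIT]. It also follows from Proposition 8 for the group of order $2n$.

Indeed, genus-zero invariants of that group with insertions from the subgroup of order $n$ are half those of the subgroup. On the corresponding subspace, its coordinates (9) are $(t_m\pm\pi)/2$. The identity $\cot\phi+\cot(\phi+\frac\pi2)=2\cot2\phi$ shows that the three-point functions of (1) are halved in the same way.

Every non-cyclic $\Gamma_p$ contains $-1$. Lemma 2 and Proposition 8 therefore show that **every $\Omega^{\mathcal X}$ satisfies $(*)$ for all $a$.**

## 5. General $J$: degree zero

Let $\circ$ be the product (1) at $Q=0$. It is obtained by replacing the cotangents by
$$c_\alpha=\cot\tfrac{(\alpha,t)}2\quad(\alpha\in\Delta_J^+),\qquad c_\alpha=-\mathrm i\quad(\alpha\in\Delta^+\setminus\Delta_J).$$
Equivalently, it is the cup product of $Y$ corrected by the contracted curves.

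**Lemma 9.** *The product $\circ$ is the quantum product of $\mathcal X$ at $Q=0$.*

*Proof.* On both sides, an untwisted class $u$ acts by cup product on untwisted classes, and by the scalar $u|_p$ on $\mathfrak h_p$. Classes over different singular points multiply to zero. It remains to compare three-point functions on a single $\mathfrak h_p$.

Near $p$, a finite cover of $T$ acts linearly on $\mathbb C^2$ and commutes with $\Gamma_p$. Its weights satisfy $\nu_1+\nu_2=2$. If $\nu_1=\nu_2$, we are done by §4. Otherwise $\Gamma_p$ is cyclic, say of order $n$.

Both three-point functions are linear in $(\nu_1,\nu_2)$. On the orbifold this holds because the rank of the obstruction bundle exceeds the dimension by one. On the resolution, the cup product term is linear, and we write the quantum correction as a multiple of $\nu_1+\nu_2$. The two agree at $(1,1)$, so it suffices to compare them at $(1,-1)$.

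At these weights, (5) kills the orbifold invariants with more than three insertions. The invariant $\langle e_{\gamma_j},e_{\gamma_k},e_{\gamma_l}\rangle$ equals $\nu_2/n=-1/n$ if $j+k+l=n$. It equals $\nu_1/n=1/n$ if $j+k+l=2n$, and is zero otherwise.

On the resolution, $z_1^{n-j}/z_2^j$ is a coordinate on $C_j$ vanishing at $C_{j+1}$. The only nonzero triple intersections are therefore $[C_j]^2[C_{j+1}]=-n$ and $[C_j][C_{j+1}]^2=n$. So the cubic form on $\mathfrak h_p$ is $-\mathrm in\sum_ma_mb_mc_m$. By (9), its value on the same three classes is $n^{-2}\sum_m\eta_m^{-(j+k+l)}$. This agrees with the orbifold value. ∎

## 6. General $J$: positive degree

Expand the genus-zero potentials by degree in $Q$, as $\sum F_{\mathcal X}^\beta$ and $\sum F_Y^\beta$. For $\beta\ne0$, formula (1) gives the finite sum

$$F_Y^\beta=2\sum_{\substack{d\ge1,\ \alpha\in\Delta^+\\ d\alpha\equiv\beta\bmod\mathfrak h_J}}d^{-3}q^{d\alpha}. \tag{10}$$

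It is invariant under the Weyl group $W_J$ of $\Delta_J$.

We prove $F_{\mathcal X}^\beta=F_Y^\beta$ by induction on $\beta$. Assume equality in smaller degrees, and put $P=F_{\mathcal X}^\beta-F_Y^\beta$. This is $Q^\beta$ times a power series in $x$. Vector subscripts will denote derivatives.

### 6.1. Three linear constraints

**WDVV.** Subtracting the degree $\beta$ parts of the two WDVV equations gives

$$P_{a\circ b,c,d}+P_{a,b,c\circ d}\quad\text{is symmetric in }a,b,c,d. \tag{L1}$$

**Getzler's relation.** The genus-zero and genus-one potentials $F,\mathcal G$ of a CohFT satisfy the following equation ([Ge], in the form of [DZ, §6]):
$$\begin{aligned}0={}&3\mathcal G_{a\star a,a\star a}-4\mathcal G_{a\star a\star a,a}-F_{a\star a,a,a,k}\,\mathcal G_k+2F_{aaak}\,\mathcal G_{a\star k}\\&+\tfrac16F_{aaak}F_{akll}+\tfrac1{24}F_{aaaak}F_{kll}-\tfrac14F_{aakl}F_{aakl}.\end{aligned}$$
Here $k,l$ are summed over an orthonormal basis. For both of our theories, $(*)$ gives $\mathcal G_a=-(a,1)/12$. The equation becomes
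$$F_{aaaak}F_{kll}+4F_{aaak}F_{akll}-6F_{aakl}F_{aakl}=4F_{aaaa}.$$

Choose $a\in\mathfrak h_J^\perp$ with $(\beta,a)\ne0$. Every derivative of $F^0$ of order at least four that involves $a$ vanishes. Also $\sum_l l\circ l\equiv2\sum c_\alpha\alpha$ modulo $\mathbb C1$. Subtracting the degree $\beta$ equations and dividing by $2(\beta,a)^4$ gives

$$\sum_{\alpha\in\Delta^+}c_\alpha\,\partial_\alpha P=2P. \tag{L2}$$

**A selection rule.** Fix $p$. Let $\omega_\rho\in\mathfrak h_p$ be the fundamental weights of $\Delta_p$, with $\omega_{\rm triv}=0$. Let $\gamma_\rho$ be the monodromy of a small disc transverse to $C_\rho$. For a one-dimensional character $\sigma$ of $\Gamma_p$ we have (compare [Br])

$$\sigma(\gamma_\rho)=e^{-2\pi\mathrm i(\omega_\sigma,\omega_\rho)}. \tag{11}$$

Indeed, a general section $\varphi$ of the tautological module of $\sigma$ satisfies $\varphi(\gamma z)=\sigma(\gamma)^{-1}\varphi(z)$. Its divisor on the resolution is numerically trivial, and the non-exceptional part has degree $\delta_{\sigma\rho}$ on $C_\rho$. So $\varphi$ vanishes along $C_\rho$ to the fractional order $(\omega_\sigma,\omega_\rho)$, which proves (11).

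Let $A_\sigma$ be the substitution $x_\gamma\mapsto\sigma(\gamma)x_\gamma$ at $p$. Since $\ell_{\sigma\rho}\circ A_\sigma=\ell_\rho$, it is a symmetry of the alcove. For one-dimensional $\rho$, it sends the vertex $2\pi\omega_\rho$ to $2\pi\omega_{\sigma\rho}$.

By (11), $\omega_{\sigma\rho}-\omega_\sigma\equiv\omega_\rho$ modulo the root lattice. So the linear part of $A_\sigma$ acts trivially on weights modulo roots. Automorphisms of a connected ADE diagram act faithfully on this quotient. Hence

$$A_\sigma t=wt+2\pi\omega_\sigma\quad\text{for some }w\in W_J. \tag{12}$$

We claim that

$$P\circ A_\sigma=e^{2\pi\mathrm i(\beta,\omega_\sigma)}P. \tag{L3}$$

For $F_Y^\beta$ this follows from (10) and (12). For $F^\beta_{\mathcal X}$, choose a line bundle $\mathcal L$ on $\mathcal X$ with character $\sigma$ at $p$ and trivial characters elsewhere. It exists because $\mathrm{Pic}\,Y$ is the weight lattice, which surjects onto the sum of the local class groups.

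By orbifold Riemann–Roch, a stable map of class $\beta$ satisfies $\prod\sigma(\gamma)=e^{2\pi\mathrm i\deg_\beta\mathcal L}$, where the product is over its markings at $p$. The right side is multiplicative in $\beta$. Apply this to the normalisation of an uncontracted curve $C_j$. The value is $\sigma(\gamma_\rho)$ if $C_j$ meets $C_\rho$, and $1$ if $C_j$ misses $p$. By (11), both values equal $e^{2\pi\mathrm i(\alpha_j,\omega_\sigma)}$. This proves (L3).

### 6.2. Solving the constraints

**Proposition 10.** *Let $\beta\neq0$, and let $P\in Q^\beta\,\mathbb C[[x]]$ be a nonzero solution of (L1)–(L3). Then $\beta=\alpha_j$ for some $j\notin J$, and $P$ is a multiple of $F_Y^{\alpha_j}$.*

*Proof.* **Step 1: $P$ is a finite $W_J$-invariant sum of exponentials.**

The sum of the positive roots outside $\Delta_J$ lies in $\mathfrak h_J^\perp$. So (L2) says that $P/Q^\beta$ is an eigenfunction of the vector field
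$$\mathcal E=\sum_{\alpha\in\Delta_J^+}\cot\frac{(\alpha,t)}2\,\partial_\alpha.$$
This field is the gradient of $2\sum\log\sin\frac{(\alpha,t)}2$, which is strictly concave on the product of the alcoves and tends to $-\infty$ at the boundary. Hence $\mathcal E$ has a unique zero $t^*$ there. If $\Gamma_p$ is cyclic, the $p$-component of $t^*$ is the barycentre $t_p$, by symmetry.

At most one $\Gamma_p$ is non-cyclic. For that point we must continue $P$ from $t_p$ to the $p$-component of $t^*$. The torus acts by nonzero scalars near $p$, so $p$ is an isolated fixed point. Let $u$ be the untwisted idempotent that is $0$ at $p$ and $1$ on the other fixed components. Choose an untwisted $u'$ with $u'|_p=0$ and $(\beta,u')\ne0$.

For $a,b\in\mathfrak h_p$, apply (L1) to $(a,b,u,u')$. Since $u\circ u'=u'$ and $a\circ u=b\circ u'=0$, it gives
$$P_{ab}=-\mathrm i(\beta,u)\,P_{a\circ b}.$$
Expand $P$ in the variables of the other singular points. For each coefficient, this equation expresses all second derivatives linearly through the function and its first derivatives. The coefficients of this system are analytic on the alcove of $\Delta_p$. So each coefficient of $P$ converges and continues over that convex set, and (L2) persists. In all cases, then, we may regard $P/Q^\beta$ as a formal eigenfunction of $\mathcal E$ at $t^*$.

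For a dominant weight $\omega$ of $\Delta_J$, put $m_\omega=\sum_{\mu\in W_J\omega}q^{-\mu}$. Let $\varrho_J$ be the half-sum of $\Delta_J^+$. Pair each term with its reflection in $\alpha$ and sum the resulting geometric series, as in the Heckman–Opdam theory of Jacobi polynomials. This gives
$$\mathcal Em_\omega=-2(\varrho_J,\omega)\,m_\omega+(\text{orbit sums lower in the dominance order}).$$
The lower orbit sums have different diagonal entries. So for each fundamental weight $\omega_k$ there is an eigenfunction $y_k=m_{\omega_k}+(\text{lower terms})$, with nonzero eigenvalue.

The $y_k$ vanish at $t^*$, because $\mathcal E$ does. Their Jacobian is anti-invariant with leading term a nonzero multiple of $q^{-\varrho_J}$. It is therefore a nonzero multiple of the Weyl denominator, and does not vanish at $t^*$. Thus the $y_k$ are coordinates at $t^*$, in which
$$\mathcal E=-\sum_k2(\varrho_J,\omega_k)\,y_k\,\partial/\partial y_k.$$
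All the weights have the same sign, so every formal eigenfunction is a polynomial in the $y_k$.

Hence $P$ is a finite $W_J$-invariant combination of exponentials $q^\mu$, where each $\mu-\beta$ is a weight of $\Delta_J$.

**Step 2: the exponents lie in the root lattice.**

By (12), $A_\sigma$ multiplies the orbit sum of $q^\mu$ by $e^{2\pi\mathrm i(\mu,\omega_\sigma)}$. So (L3) gives $(\mu-\beta,\omega_\sigma)\in\mathbb Z$ for all $p$ and $\sigma$. For each $p$, the $\omega_\sigma$ represent all weights modulo roots. Hence $\mu-\beta$ lies in the root lattice of $\Delta_J$.

**Step 3: an exponent $\mu$ of minimal height is a simple root.**

Expand the cotangents in (L1) and (L2) in positive powers of $q$, and take the coefficient of $q^\mu$. Equation (L2) says that $\mu$ has height $1$. Equation (L1) says that
$$(\mu,a\cup b)(\mu,c)(\mu,d)+(\mu,a)(\mu,b)(\mu,c\cup d)$$
is symmetric, where $\cup$ is the cup product of $Y$. Take $a,b\in\mu^\perp$ and $c=d\notin\mu^\perp$. It follows that $\mu^\perp$ is a unital subalgebra of codimension one in $H\cong H^*(Y^T)$.

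The fixed locus $Y^T$ consists of a central component and isolated points on chains of curves, called arms, leaving it. If $|G|$ is even, the centre is a curve, and the successive curves of each arm have weights $2,4,6,\dots$. If $|G|$ is odd, the centre is a point and the weights are $1,3,5,\dots$.

If $\mu^\perp$ contains all idempotents, then the centre is a curve and $\mu$ is proportional to its class. Having height $1$, $\mu$ is then simple.

Otherwise $\mu^\perp$ fails to separate two fixed components, so $(\mu,\cdot)$ is proportional to the difference of the two evaluations. By localisation, evaluation at the $k$-th point of an arm $C_1,C_2,\dots$, minus evaluation at the centre, is a fixed multiple of integration over
$$C_1+2C_2+\dots+kC_k,\qquad\text{respectively}\qquad C_1+3C_2+\dots+(2k-1)C_k.$$
So $\mu$ is a multiple of a difference of two such classes.

Suppose the two components are non-central and lie on different arms. By Step 2 the multiple is an integer. The height of the difference is a difference of two positive triangular numbers, or of two positive squares. It is never $\pm1$, a contradiction. In the remaining case, all coefficients of $\mu$ are integers of the same sign with sum $1$. So $\mu$ is simple.

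**Step 4.** Since $\mu\equiv\beta\ne0$ modulo $\mathfrak h_J$, we get $\mu=\beta=\alpha_j$ with $j\notin J$. Thus every nonzero solution contains the term $q^{\alpha_j}$.

This degree is not a sum of two nonzero effective degrees, so $F_Y^{\alpha_j}$ itself satisfies (L1)–(L3). Subtract a multiple of it from $P$ to cancel that term. What remains must be zero. ∎

## 7. Degree one and the end of the proof

It remains to match one nonzero coefficient in degree $\alpha_j$, for each $j\notin J$.

For each singular point $p$ on the image of $C_j$, let $C_{\rho(p)}$ be the unique curve over $p$ that meets $C_j$. The projection of $\alpha_j$ to $\mathfrak h_p$ is $-\omega_{\rho(p)}$. Since $|(\alpha_j,\alpha)|\le1$ for $\alpha\in\Delta_p$, the weight $\omega_{\rho(p)}$ is minuscule. So $d_{\rho(p)}=1$. Let $\alpha_{0,p}$ be the vector (7) for $\Gamma_p$.

**Lemma 11.** *For both $F=F_{\mathcal X}^{\alpha_j}$ and $F=F_Y^{\alpha_j}$,*
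$$\Big(\prod_p\partial_{\alpha_{0,p}}\Big)F\,\Big|_{x=0}=2Q_j\prod_p2\sin\big(\pi\theta_{\gamma_{\rho(p)}}\big),$$
*where the products run over the singular points on the image of $C_j$.*

*Proof for $\mathcal X$.* Consider genus-zero stable maps of this degree with one twisted marking at each $p$ and no other markings. Stability excludes contracted components. So the only such map is the normalisation $f$ of the curve. Its markings lie in the sectors $\gamma_{\rho(p)}$, and it has no automorphisms.

At a marking of order $r$, let the lift of $f$ to $\mathbb C^2$ vanish to order $e$. The curve $C_{\rho(p)}$ has multiplicity $d_{\rho(p)}=1$ in the fundamental cycle, so some invariant function vanishes to order exactly $r$ along the lift. There are no linear invariants, so $2e\le r$.

In an orbifold coordinate $w$, the saturated image of $df$ is generated by $w^{1-e}\partial_w$. By the symplectic form, the quotient is generated by $w^{e-1}dw$, twisted by the character $\mathbb C_2$ of weight $2$. Since $e<r$, taking invariants gives the following exact sequence on the coarse curve:
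$$0\to T_{\mathbb P^1}(-\text{markings})\to(f^*T\mathcal X)^{\rm inv}\to K_{\mathbb P^1}\otimes\mathbb C_2\to0.$$
So $f$ is rigid, and its obstruction space is a line of weight $2$. The invariant is $2$, and (7) gives the formula.

*Proof for $Y$.* A $J$-antidominant root $\alpha\equiv\alpha_j$ satisfies $2=(\alpha,\alpha)\le(\alpha,\alpha_j)$, so it equals $\alpha_j$. The roots in (10) thus form one $W_J$-orbit, and
$$F_Y^{\alpha_j}=2Q_j\prod_pm_{\omega_{\rho(p)}}.$$
It suffices to prove, for a minuscule weight $\omega_\rho$ of a group $\Gamma$ and $m=m_{\omega_\rho}$, that

$$\partial_{\alpha_0}m\,(t_p)=2\sin\pi\theta_{\gamma_\rho}. \tag{13}$$

*Type $A_{n-1}$.* For $\rho=\chi_k$, equation (11) gives $\gamma_\rho=\gamma_k$. The function $m$ is the $k$-th elementary symmetric function of the $e^{-\mathrm it_l}$. By (9), their $k$-th power sum is $(-1)^{k-1}kx_k+O(x^2)$ for $0<k<n$. Newton's identities give $m=x_k+O(x^2)$, which proves (13).

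For non-cyclic $\Gamma$, the curve $C_\rho$ ends an arm, say of $k-1$ curves. The invariant curve leaving that end has weight $2k$ and lifts to a line in $\mathbb C^2$. So $\theta_{\gamma_\rho}=1/(2k)$. Put $u=\pi/|\Gamma|$, so that $(\alpha_{\rho'},t_p)=2d_{\rho'}u$ for every simple root.

*Type $D_{n+2}$.* Here $u=\pi/(4n)$ and $\alpha_0=-\varepsilon_1-\varepsilon_2$, and
$$t_p=\big(\pi,(4n-2)u,\dots,6u,2u,0\big).$$
For the vector weight, $m=\sum2\cos t_l$, and the derivative is $2\sin2u=2\sin\frac\pi{2n}$. For a half-spin weight, $m=\frac12\prod2\cos(t_l/2)$ on the hyperplane $t_{n+2}=0$. The derivative is
$$\prod_{l=1}^n2\cos\big((2l-1)u\big)=\sqrt2=2\sin\tfrac\pi4.$$

*Types $E_6$ and $E_7$.* The weights not orthogonal to $\alpha_0$ contribute $2\cos\frac{(\alpha_0,t)}2\cdot m'$ to $m$. Here $m'$ is the character of a standard representation of $\alpha_0^\perp=A_5$, respectively of the vector representation of $\alpha_0^\perp=D_6$. So the derivative is $2\sin u\cdot m'(t_p)$.

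For $E_6$, $u=\pi/24$, and the weights of $m'$ take the values $\pm3u,\pm7u,\pm9u$. Since $\cos7u+\cos9u=\cos u$, the derivative is
$$4\sin u\,(\cos u+\cos3u)=2\sin4u=2\sin\tfrac\pi6.$$

For $E_7$, $u=\pi/48$, and the values are $\pm u,\pm5u,\pm13u,\pm19u,\pm23u,\pm25u$. Since $\cos13u+\cos19u=\cos3u$ and $\cos23u+\cos25u=0$, the derivative is
$$4\sin u\,(\cos u+\cos3u+\cos5u)=2\sin6u=2\sin\tfrac\pi8.$$

Type $E_8$ has no minuscule weight. This proves (13). ∎

**Proof of the Theorem.** Rationality is Proposition 3. Lemma 9 starts the induction of §6. Proposition 10 shows that $P=0$ unless $\beta=\alpha_j$, in which case $P$ is a multiple of $F_Y^{\alpha_j}$. The coefficient in Lemma 11 is nonzero and is the same for both theories, so this multiple is zero. Hence the quantum product of $\mathcal X$ is (1).

The substitution $t=D+\sum t_p+x$ is a local analytic isomorphism between the coordinates $(Q,x)$ and $q$. It embeds $\mathbb C(q)$ in the fraction field of $\mathbb C[[Q,x]]$, compatibly with derivations.

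Over the algebraic closure of that field, $\Omega^{\mathcal X}$ is semisimple with product (1). It satisfies (3), and it satisfies $(*)$ by §4. Its $R$-matrix is therefore admissible, and Proposition 3 gives $\Omega^{\mathcal X}=\Omega^Y$. Finally, a rational function that equals a formal power series at a point is regular there. ∎
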